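\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bb}{\boldsymbol{\beta}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title[Inverse scattering for the Benjamin--Ono equation]{Inverse scattering for the Benjamin--Ono equation with large square integrable data}
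\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the inverse scattering problem for the Benjamin--Ono equation on the line with no smallness assumption. We prove that the scattering map is a homeomorphism from the space of real square integrable potentials onto an explicit set of data, and that the potential is recovered from a linear system and a scalar differential equation. For decaying potentials, we deduce that the nonlocal Riemann--Hilbert problem of Fokas and Ablowitz has exactly one solution.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

The subject of this paper is the inverse scattering transform for the Benjamin--Ono equation,
\begin{equation}\label{eq:BO}
\partial_tu-\partial_x|D|u+\partial_x(u^2)=0,\qquad u(0,x)=u_0(x).
\end{equation}
Here $D=-\ii\partial_x$, and $u$ is real valued, as are all the potentials below. This model for long internal waves goes back to \cite{Ben67}, and it generates a continuous flow on $L^2(\R)$, see \cite{KLV24} and the references there. Let $\Pi$ be the orthogonal projector onto the Hardy space $L^2_+$ of functions with nonnegative frequencies. The Lax operator of \eqref{eq:BO} is
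\[
L_u=D-T_u,\qquad T_uf=\Pi(uf),\quad f\in L^2_+ .
\]

In 1983, Fokas and Ablowitz \cite{FA83} proposed to solve \eqref{eq:BO} by recovering $u$ from the scattering data of $L_u$. The direct half of their program was refined in \cite{KM98}, and made rigorous for decaying potentials by Wu \cite{Wu16,Wu17}, see also \cite{BGGM25}. The inverse half is a nonlocal Riemann--Hilbert problem. Inversion was achieved for small data by Coifman and Wickerhauser \cite{CW90}, and for finite multisolitons by Sun \cite{Sun21}. For large data the problem has remained open, as recalled in the introduction of the recent survey \cite{GGM26b}. The soliton resolution theorems of \cite{GGM26a,GG26} bypass it by means of the explicit formula of \cite{Ger23}; see also \cite{BKV26,PT26} for the long-time behavior of rough solutions. On the torus, the corresponding inverse problem was solved in $L^2$ by G\'erard and Kappeler \cite{GK21}.

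Our aim is to solve the inverse problem on the line, for all potentials in $L^2(\R)$. We begin with the set of data.

\begin{definition}[Scattering data]\label{def:data}
We denote by $\mathscr S$ the set of triples $s=((\lambda_j),(\gamma_j),\beta)$, where $\lambda_1<\lambda_2<\dots<0$ is a sequence of length $N\in\{0,1,\dots,\infty\}$, $(\gamma_j)$ is a real sequence of the same length, $\beta\in L^2((0,\infty),\C)$, and
\[
E(s):=2\pi\sum_j|\lambda_j|+\frac1{2\pi}\int_0^\infty|\beta(\lambda)|^2\dd\lambda<\infty .
\]
We write $\beta_j:=\sqrt{2\pi|\lambda_j|}$ and $p_j:=\gamma_j+\ii/(2|\lambda_j|)$, and we set $\lambda_j=0$ for $j>N$. We give $\mathscr S$ the metrizable topology in which $s^n\to s$ means that $(\lambda_j^n)\to(\lambda_j)$ in $\ell^1$, $\gamma_j^n\to\gamma_j$ whenever $\lambda_j<0$, and $\beta^n\to\beta$ in $L^2$.
\end{definition}

Let $u\in L^2(\R)$. The negative eigenvalues $\lambda_j$ of $L_u$ are simple. Let $\varphi_j$ be the normalized eigenfunctions, and let $X^*$ be the adjoint in $L^2_+$ of multiplication by $x$. Following \cite{GG26}, we set $\gamma_j=-\Re\langle X^*\varphi_j,\varphi_j\rangle$. In Section~\ref{sec:direct}, we show that the positive spectrum is diagonalized by a distorted Fourier transform, whose kernel $m(x,\lambda)$ is singled out by the condition
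\begin{equation}\label{eq:Jost}
\lim_{x\to-\infty}\ee^{-\ii\lambda x-\ii U(x)}m(x,\lambda)=1\quad(\lambda>0),\qquad U(x):=\int_0^xu(y)\dd y.
\end{equation}
We define $\beta$ as the distorted Fourier transform of $\Pi u$, and $\mathcal S(u):=((\lambda_j),(\gamma_j),\beta)$.

\begin{theorem}[The scattering map]\label{thm:main}
The map $\mathcal S$ is a homeomorphism from $L^2(\R,\R)$ onto $\mathscr S$, and $\|u\|_{L^2}^2=2E(\mathcal S(u))$.
\end{theorem}

The inverse map is computed from the equations of \cite{FA83}. Given $s\in\mathscr S$ and $x\in\R$, they read
\begin{align}
M(\lambda)&=a+\sum_j\frac{\beta_jf_j}{\lambda_j-\lambda}+\frac1{2\pi}\int_0^\infty\frac{\beta(\xi)f(\xi)}{\xi-\lambda}\dd\xi,\label{eq:FA1}\\
M(\lambda)&=\frac{\beta_jf_j}{\lambda_j-\lambda}-\ii\beta_j(x+p_j)f_j+O(\lambda-\lambda_j)\qquad\text{as }\lambda\to\lambda_j,\label{eq:FA2}\\
\partial_\lambda\big(\ee^{-\ii\lambda x}f(\lambda)\big)&=-\frac{\overline{\beta(\lambda)}}{2\pi\lambda}\,\ee^{-\ii\lambda x}M(\lambda+\ii0)\qquad\text{for a.e. }\lambda>0.\label{eq:FA3}
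\end{align}
A \emph{solution} consists of a number $a\in\C$, a sequence $(f_j)\in\ell^2$, and a locally absolutely continuous function $f$ on $(0,\infty)$, square integrable near $0$ and bounded near $\infty$. We shall see that, for every solution, the limits
\[
\nu:=\lim_{\lambda\to+\infty}\ee^{-\ii\lambda x}f(\lambda),\qquad b:=-\lim_{\epsilon\to0}\ii\epsilon\,M(\ii\epsilon)\overline{M(-\ii\epsilon)}
\]
exist, and that $b$ is real. We call the solution \emph{admissible} if $b\geq0$.

\begin{theorem}[Reconstruction]\label{thm:rec}
Let $s\in\mathscr S$. For every $x\in\R$ and $(a,\nu)\in\C^2$, the system \eqref{eq:FA1}--\eqref{eq:FA3} has exactly one admissible solution with these values of $a$ and $\nu$. Denote by $M^{a,\nu}(x,\lambda)$ the corresponding function $M$. As $\lambda\to\ii\infty$, the limits
\[
A(x)=-\lim\lambda\big(M^{1,0}(x,\lambda)-1\big),\qquad B(x)=-\lim\lambda M^{0,1}(x,\lambda)
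\]
exist in $L^2_{\mathrm{loc}}(\R)$. The potential $\mathcal S^{-1}(s)$ is the derivative of the unique solution of
\begin{equation}\label{eq:ODE}
U'=2\Re\big(A+B\ee^{\ii U}\big),\qquad U(0)=0.
\end{equation}
\end{theorem}

For a decaying potential, it is customary to use the Jost function $m_-$, which behaves like $\ee^{\ii\lambda x}$ at $-\infty$. The associated coefficient is $\beta_-=\beta\exp(-\ii\int_{-\infty}^0u)$. Normalizing at $+\infty$ instead amounts to the reflection $x\mapsto-x$. With this convention, no differential equation is needed.

\begin{theorem}[The Fokas--Ablowitz problem]\label{thm:FA}
Let $u\in L^\infty(\R)$ satisfy $xu\in L^2(\R)$. For every $x\in\R$, the system \eqref{eq:FA1}--\eqref{eq:FA3} with data $((\lambda_j),(\gamma_j),\beta_-)$ and $a=1$ has exactly one solution such that $M(\pm\ii\epsilon)$ and $f(\epsilon)$ tend to the same finite limit as $\epsilon\to0^+$. Moreover, $-\lambda(M-1)\to\Pi u$ in $L^2(\R)$ as $\lambda\to\ii\infty$. In particular, these data determine $u$ within this class.
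\end{theorem}

\begin{corollary}[The flow in scattering coordinates]\label{cor:flow}
Along the solution of \eqref{eq:BO} with $u_0\in L^2(\R)$, the eigenvalues $\lambda_j$ are constant, and
\[
\gamma_j(t)=\gamma_j(0)+2\lambda_jt,\qquad\beta(t,\lambda)=\ee^{\ii\vartheta(t)+\ii t\lambda^2}\beta(0,\lambda)
\]
for some real number $\vartheta(t)$. If $u_0$ is a Schwartz function, then $\beta_-(t,\lambda)=\ee^{\ii t\lambda^2}\beta_-(0,\lambda)$, and $u(t)$ is given by Theorem~\ref{thm:FA}.
\end{corollary}

Let us comment on these results. There is no genericity assumption, and infinitely many solitons may coexist with radiation. The phase $\vartheta(t)$ appears because $\int_{-\infty}^0u$ has no meaning in $L^2$, and we do not give a formula for it in terms of the initial scattering data. Nor do we characterize the image under $\mathcal S$ of weighted spaces.

Our starting point is the method of Gassot and G\'erard \cite{GG26}. They showed that the identity satisfied by $X^*\varphi_j$ requires no decay of the potential, and they used a Plancherel formula to turn weak limits into strong ones. That identity gives \eqref{eq:FA2}, and that passage to the limit gives surjectivity. The main new difficulty lies at $\lambda=0$, where the classical boundary condition has no evident meaning for general data. We replace it by a condition at $\lambda=\infty$. The resulting linear problem is coercive, because its boundary term at $0$ is a Hermitian form of rank at most one. Several other ideas are borrowed. The factor $\ee^{\ii U}$ is a form of Tao's gauge \cite{Tao04}. Residue identities for products of eigenfunctions are classical in finite gap theory \cite{DK91}, and operator models were used for related inverse problems in \cite{GK21,Sun21,GP22}.

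The paper is organized as follows. Section~\ref{sec:Lax} collects properties of the Lax operator. In Section~\ref{sec:system}, we prove the basic estimates for the linear system. We construct $\mathcal S$ in Section~\ref{sec:direct}, and we show that it is injective in Section~\ref{sec:unique}. In Section~\ref{sec:model}, we build a potential from each element of a dense subset of $\mathscr S$. The main results are proved in Section~\ref{sec:proofs}.

\section{The Lax operator and its eigenfunctions}\label{sec:Lax}

We write $\langle f,g\rangle=\int f\overline g$, and $H^s_+$ for the elements of $H^s(\R)$ with nonnegative frequencies. The operator $X$ of multiplication by $x$ is symmetric on $L^2_+$. The domain of its adjoint is defined by $\widehat f\in H^1(0,\infty)$. With $I_+(f):=\widehat f(0^+)$, we have
\begin{equation}\label{eq:Xstar}
X^*f=xf+\frac{I_+(f)}{2\ii\pi},\qquad\langle X^*f,g\rangle-\langle f,X^*g\rangle=-\frac{\ii}{2\pi}I_+(f)\overline{I_+(g)}.
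\end{equation}
For $\Im z>0$, the function $e_z(x)=\frac{\ii}{2\pi(x-\overline z)}$ satisfies
\[
\langle f,e_z\rangle=f(z),\qquad X^*e_z=\overline ze_z,\qquad I_+(e_z)=1.
\]
As $z\to x\in\R$, it converges in $H^{-1}$ to $e_x:=\Pi\delta_x$.

Let $u\in L^2(\R)$. Multiplication by $u$ is compact from $H^1$ to $L^2$. Hence $L_u$ is self-adjoint on $H^1_+$, with essential spectrum $[0,\infty)$. By the inequality $\|f\|_{L^\infty}^2\leq\|f\|_{L^2}\|f'\|_{L^2}$, the norm $\|u\|_{L^2}$ controls the lower bound of $L_u$. For fixed $\lambda\notin\R$, it also controls the norms of $R(\lambda)=(L_u-\lambda)^{-1}$ from $L^2_+$ to $H^1_+$ and from $H^{-1}_+$ to $L^2_+$. We set
\[
M(x,\lambda):=1+(R(\lambda)\Pi u)(x).
\]
We define spectral measures by requiring, for $\phi\in C_c(\R)$,
\begin{gather*}
\int\phi\dd\mu_{x,y}=\langle\phi(L_u)e_y,e_x\rangle,\qquad\int\phi\dd\tau_x=\langle\phi(L_u)\Pi u,e_x\rangle,\\
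\int\phi\dd\sigma=\langle\phi(L_u)\Pi u,\Pi u\rangle.
\end{gather*}
Thus $M(x,\lambda)=1+\int(\xi-\lambda)^{-1}\dd\tau_x(\xi)$, and
\begin{equation}\label{eq:bound}
\sup_{x\in\R}\left(\int\frac{\dd\mu_{x,x}}{1+\xi^2}+\int\frac{\dd|\tau_x|}{1+|\xi|}\right)\leq C(\|u\|_{L^2}).
\end{equation}

\begin{lemma}\label{lem:weak}
Assume that $u_n\rightharpoonup u$ in $L^2$, and let $\lambda\notin\R$. Then $R_n(\lambda)\to R(\lambda)$ strongly from $H^{-1}_+$ to $L^2_+$, $M_n(x,\lambda)\to M(x,\lambda)$, and the measures $\mu^n_{x,y}$, $\tau^n_x$ converge vaguely to $\mu_{x,y}$, $\tau_x$. If $u_n\to u$ in $L^2$, then the resolvents converge in the operator norm of $L^2_+$, and $\sigma_n\to\sigma$ narrowly.
\end{lemma}

\begin{proof}
For $g\in H^1$, multiplication by $g$ is compact from $L^2$ to $H^{-1}$, so $(u_n-u)g\to0$ in $H^{-1}$. The resolvent identity then gives strong convergence on $L^2_+$, which extends to $H^{-1}_+$ by the uniform bounds. Consequently $R_n(\lambda)e_x$ and $\phi(L_{u_n})e_x$ converge in $L^2$, and the first assertions follow. The last one follows from the resolvent identity as well.
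\end{proof}

The next statement is \cite[Proposition 3.1 and Corollary 3.2]{GG26}. The identity for $|\langle\varphi,\Pi u\rangle|$ is due to Wu \cite{Wu16}, see also \cite{BKV25}.

\begin{proposition}[See \cite{GG26}]\label{prop:GG}
Let $u\in L^2(\R)$ and $L_u\varphi=\lambda\varphi$ with $\lambda<0$. Then $\varphi$ belongs to the domain of $X^*$, $X^*\varphi\in H^1_+$, and
\[
(L_u-\lambda)X^*\varphi=-\ii\varphi+\frac{\ii\langle\varphi,\Pi u\rangle}{2\pi|\lambda|}\Pi u.
\]
Moreover, $|\lambda|I_+(\varphi)=\langle\varphi,\Pi u\rangle$ and $|\langle\varphi,\Pi u\rangle|^2=2\pi|\lambda|\|\varphi\|^2_{L^2}$.
\end{proposition}

In particular the negative eigenvalues are simple, and we fix the phase of $\varphi_j$ by $\langle\Pi u,\varphi_j\rangle=\beta_j$. Then $I_+(\varphi_j)=2\pi/\beta_j$, and \eqref{eq:Xstar} gives $\langle X^*\varphi_j,\varphi_j\rangle=-p_j$. The proposition says that $-\ii\beta_j(X^*+p_j)\varphi_j$ is the constant term in the Laurent expansion of $R(\lambda)\Pi u$ at $\lambda_j$. Since $X^*\varphi_j=x\varphi_j-\ii/\beta_j$, the function $M(x,\cdot)$ satisfies \eqref{eq:FA2} with $f_j=\varphi_j(x)$. Equivalently, $h(\lambda)=(\lambda_j-\lambda)M(x,\lambda)$ satisfies
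\begin{equation}\label{eq:h}
h(\lambda_j)=\beta_j\varphi_j(x),\qquad h'(\lambda_j)=\ii(x+p_j)h(\lambda_j).
\end{equation}

\begin{lemma}[Stability of solitons]\label{lem:eig}
Let $u_n\rightharpoonup u$ in $L^2$. Assume that a fixed disc centered at $\lambda_*<0$ contains exactly one eigenvalue $\lambda^n$ of $L_{u_n}$, with parameter $p^n$, and that $\lambda^n\to\lambda_*$. Then $\lambda_*$ is an eigenvalue of $L_u$ if and only if $p^n$ converges. In that case the limit is the parameter of $\lambda_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:bound} and Lemma~\ref{lem:weak}, the holomorphic functions $(\lambda^n-\lambda)M_n(x,\lambda)$ converge near $\lambda_*$ to $h(\lambda)=(\lambda_*-\lambda)M(x,\lambda)$. If $\lambda_*$ is an eigenvalue, we choose $x$ with $h(\lambda_*)\neq0$, and \eqref{eq:h} gives the convergence of $p^n$ to the right limit. Suppose now that $p^n$ converges and that $\lambda_*$ is not an eigenvalue. Then $h(\lambda_*)=0$, and \eqref{eq:h} yields $M(x,\lambda_*)=0$ for every $x$. This is impossible since $M(\cdot,\lambda_*)-1\in H^1$.
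\end{proof}

We turn to the continuous spectrum. Set
\[
G_\lambda(x)=\frac1{2\pi}\int_0^\infty\frac{\ee^{\ii x\xi}}{\xi-\lambda}\dd\xi,\qquad\lambda\notin[0,\infty),
\]
so that $M=1+G_\lambda*(uM)$. We shall use the following known facts.

\begin{proposition}[See \cite{Wu16,Wu17,BGGM25}]\label{prop:known}
Let $u\in L^\infty(\R)$ satisfy $xu\in L^2(\R)$.
\begin{enumerate}
\item The operator $L_u$ has finitely many negative eigenvalues \cite{Wu16}.
\item For $\lambda>0$ and $h_0\in L^\infty$, the equation $h=h_0+G_{\lambda+\ii0}*(uh)$ has a unique bounded solution \cite{Wu17}. For $h_0=1$ it is $M(x,\lambda+\ii0)$. For $h_0=\ee^{\ii\lambda x}$ we denote it by $m_-(x,\lambda)$, and we set $\beta_-(\lambda)=\int u\,\overline{m_-(\cdot,\lambda)}$.
\item For every $x$, $M(x,\pm\ii\epsilon)$ and $m_-(x,\epsilon)$ have the same finite limit as $\epsilon\to0^+$, which is zero for generic potentials \cite[Section 5]{Wu17}.
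\item If $u\in C_c^\infty(\R)$, the map $f\mapsto\int f\,\overline{m_-}$ is an isometry from the positive spectral subspace of $L_u$ into $L^2((0,\infty),\mathrm d\lambda/2\pi)$, which turns $L_u$ into multiplication by $\lambda$ \cite[Theorem 26]{BGGM25}.
\end{enumerate}
\end{proposition}

Items (1) and (3) are needed only for Theorem~\ref{thm:FA}. An integration by parts gives $(x+\ii\partial_\lambda)G_\lambda=-\ii/(2\pi\lambda)$. Hence, for $u\in C_c^\infty(\R)$ and $g$ depending smoothly on $\lambda$,
\begin{equation}\label{eq:commG}
(x+\ii\partial_\lambda)\big(G_\lambda*(ug)\big)=-\frac{\ii}{2\pi\lambda}\int ug+G_\lambda*\big(u\,(x+\ii\partial_\lambda)g\big),
\end{equation}
and the same holds for $G_{\lambda+\ii0}$. This is the counterpart of Proposition~\ref{prop:GG} away from the eigenvalues.

\begin{proposition}\label{prop:kernel}
For $u\in L^2(\R)$, $x\in\R$ and $\lambda\notin\R$,
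\begin{equation}\label{eq:kernel}
M(x,\lambda)\overline{M(x,\overline\lambda)}=-2\pi\lambda\int\frac{\dd\mu_{x,x}(\xi)}{(\xi-\lambda)^2}.
\end{equation}
Moreover, $\sigma$ and $\tau_x$ have no atom in $[0,\infty)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:weak}, it suffices to prove \eqref{eq:kernel} for $u\in C_c^\infty(\R)$. The function $g=R(\lambda)e_y$ solves $g=G_\lambda(\cdot-y)+G_\lambda*(ug)$, and $1+\int ug=\overline{M(y,\overline\lambda)}$. By \eqref{eq:commG}, $h=(x-y+\ii\partial_\lambda)g$ solves
\[
h=c+G_\lambda*(uh),\qquad c=-\frac{\ii}{2\pi\lambda}\overline{M(y,\overline\lambda)},
\]
so that $h=cM(\cdot,\lambda)$. The singularity of $g$ at $y$ is logarithmic and $\partial_\lambda g=R(\lambda)^2e_y$ is continuous. Letting $x\to y$, we obtain \eqref{eq:kernel}.

Let $P$ be the spectral projector of $L_u$ onto $\{\lambda_0\}$, with $\lambda_0\geq0$. Multiply \eqref{eq:kernel} by $(\lambda-\lambda_0)^2$ and let $\lambda\to\lambda_0$ vertically. This gives $|(P\Pi u)(x)|^2=-2\pi\lambda_0\,\mu_{x,x}(\{\lambda_0\})\leq0$, so $P\Pi u=0$.
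\end{proof}

Notice that we do not exclude a kernel for $L_u$. We have only shown that it is orthogonal to $\Pi u$.

\section{Estimates for the linear system}\label{sec:system}

In this section, we fix $s\in\mathscr S$ and $x\in\R$. For a solution of \eqref{eq:FA1}--\eqref{eq:FA3}, we write $M^\pm(\lambda)=M(\lambda\pm\ii0)$. On $(0,\infty)$, these boundary values are attained in $L^2_{\mathrm{loc}}$, and $M^+-M^-=\ii\beta f$. We set
\[
g(\lambda)=\ee^{-\ii\lambda x}f(\lambda),\qquad K=|a|+\Big(\sum_j|f_j|^2+\int_0^\infty\frac{|f(\xi)|^2}{1+\xi^2}\dd\xi\Big)^{1/2}.
\]

\begin{lemma}[Regularity]\label{lem:reg}
Let $\epsilon>0$, and cover $[\epsilon/2,\infty)$ by finitely many open intervals $I\subset(\epsilon/4,\infty)$ such that $\|\beta\|^2_{L^2(I)}\leq\pi\inf I$. There is a constant $C$, depending only on $\epsilon$, on the cover and on an upper bound for $E(s)$, such that
\[
\|f\|_{L^\infty(\epsilon,\infty)}+\|M^+-a\|_{L^2(\epsilon,\infty)}\leq CK.
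\]
The limit $\nu=g(\infty)$ exists, and
\begin{equation}\label{eq:equi}
|g(\lambda')-g(\lambda)|\leq CK\lambda^{-1/2}\|\beta\|_{L^2(\lambda,\lambda')},\qquad\epsilon\leq\lambda<\lambda'\leq\infty.
\end{equation}
If $\nu=0$, then $f\in L^2(0,\infty)$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity on $[\epsilon/2,\infty)$ subordinate to the cover, each element being constant near $\infty$. Let $\chi$ be the element supported in $I$. For $\lambda\in I$ and $\xi\geq-E(s)/2\pi$, we have $|\chi(\lambda)-\chi(\xi)|\leq C|\lambda-\xi|/(1+|\xi|)$. Therefore \eqref{eq:FA1} gives
\[
\chi M^+=\ii\,\Pi(\chi\beta f)+r,\qquad\|r\|_{L^\infty(I)}\leq CK,
\]
where $\Pi$ acts in the variable $\lambda$. By \eqref{eq:FA3},
\[
\|\chi g\|_{L^\infty}\leq\|(\chi g)'\|_{L^1}\leq CK+\frac{\|\beta\|_{L^2(I)}^2}{2\pi\inf I}\|\chi g\|_{L^\infty}.
\]
The last term is finite and can be absorbed, so $|f|\leq CK$ on $[\epsilon/2,\infty)$. In \eqref{eq:FA1}, the contribution of $\xi>\epsilon/2$ is then bounded by $CK$ in $L^2$, and the remaining part of $M^+-a$ is at most $CK/\lambda$ for $\lambda\geq\epsilon$. This proves the first estimate, and \eqref{eq:equi} follows from \eqref{eq:FA3}. If $\nu=0$, we get
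\[
|f(\lambda)|\leq|a|\int_\lambda^\infty|\beta(\xi)|\frac{\dd\xi}\xi+\frac{CK}\lambda,\qquad\lambda\geq\epsilon,
\]
and we conclude by Hardy's inequality.
\end{proof}

The following identity is the central point of the paper.

\begin{proposition}[Bilinear identity]\label{prop:bil}
Consider two solutions, labelled $1$ and $2$, and set
\[
\mathrm d\rho=\sum_jf_j^1\overline{f_j^2}\,\delta_{\lambda_j}+\frac1{2\pi}\mathbf 1_{\xi>0}f^1\overline{f^2}\dd\xi.
\]
There exists $b_{12}\in\C$ such that, for $\lambda\notin\R$,
\begin{equation}\label{eq:bil}
M_1(\lambda)\overline{M_2(\overline\lambda)}+2\pi\lambda\int\frac{\dd\rho(\xi)}{(\xi-\lambda)^2}=a_1\overline{a_2}-\nu_1\overline{\nu_2}-\frac{b_{12}}\lambda.
\end{equation}
Moreover, $\lambda M_1(\lambda)\overline{M_2(\overline\lambda)}\to-b_{12}$ as $\lambda\to0$ along the imaginary axis, and
\begin{equation}\label{eq:rank}
b_{21}=\overline{b_{12}},\qquad|b_{12}|^2=b_{11}b_{22}.
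\end{equation}
\end{proposition}

\begin{proof}
Denote by $\Phi$ the left-hand side of \eqref{eq:bil}. It satisfies
\begin{equation}\label{eq:growth}
|\Phi(\lambda)|\leq C(1+|\lambda|)^3|\Im\lambda|^{-2}.
\end{equation}
We claim that $\Phi$ extends holomorphically to $\C\setminus\{0\}$. By \eqref{eq:FA2} and the identity $\beta_j^2\Im p_j=\pi$, the polar part of the first term at $\lambda_j$ is
\[
f_j^1\overline{f_j^2}\left(\frac{2\pi|\lambda_j|}{(\lambda_j-\lambda)^2}+\frac{2\pi}{\lambda_j-\lambda}\right),
\]
and the second term has the opposite polar part. Across $(0,\infty)$, the jump of the first term is, by \eqref{eq:FA3},
\[
M_1^+\overline{M_2^-}-M_1^-\overline{M_2^+}=\ii\overline\beta M_1^+\overline{f^2}+\ii\beta f^1\overline{M_2^+}=-2\ii\pi\lambda\big(f^1\overline{f^2}\big)'.
\]
The second term has the opposite jump in the sense of distributions. A holomorphic function with the bound \eqref{eq:growth} and equal distributional boundary values on an interval extends across it \cite[Section 3.1]{Hor90}. This proves the claim.

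Now apply the mean value inequality to $\log|\Phi|$ on the disc of center $\lambda$ and radius $|\lambda|/2$. By \eqref{eq:growth}, $\Phi$ has at most poles at $0$ and $\infty$, so it is a Laurent polynomial. We identify it along the imaginary axis. As $\lambda\to0$, dominated convergence gives $\lambda M_k(\lambda)\to0$ and $\lambda^2\int(\xi-\lambda)^{-2}\dd\rho\to0$. As $\lambda\to\infty$, we have $M_k(\lambda)\to a_k$, and the second term of $\Phi$ tends to $-\nu_1\overline{\nu_2}$ because $f^1\overline{f^2}\to\nu_1\overline{\nu_2}$. This proves \eqref{eq:bil} and the formula for $b_{12}$. That formula implies $b_{21}=\overline{b_{12}}$ and $b_{12}b_{21}=b_{11}b_{22}$.
\end{proof}

\begin{corollary}[Coercivity]\label{cor:coer}
The admissible solutions form a vector space. For an admissible solution with $\nu=0$, the limit $A=-\lim_{\lambda\to\ii\infty}\lambda(M(\lambda)-a)$ exists, and
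\begin{equation}\label{eq:A}
|A|\leq\frac{E(s)}\pi|a|.
\end{equation}
An admissible solution with $a=\nu=0$ is zero.
\end{corollary}

\begin{proof}
By \eqref{eq:rank}, the Hermitian form $b$ is nonnegative on the span of two admissible solutions. This proves the first assertion. If $\nu=0$, Lemma~\ref{lem:reg} shows that
\[
\mathcal N^2:=\sum_j|f_j|^2+\frac1{2\pi}\int_0^\infty|f|^2<\infty.
\]
Hence $A=\sum_j\beta_jf_j+\frac1{2\pi}\int\beta f$ and $|A|\leq E(s)^{1/2}\mathcal N$. We use \eqref{eq:bil} with two equal solutions, and compare the terms of order $1/\lambda$ as $\lambda\to\ii\infty$. This gives
\[
2\pi\mathcal N^2+b=2\Re(\overline aA).
\]
Since $b\geq0$, we obtain $\pi\mathcal N\leq E(s)^{1/2}|a|$, and both remaining assertions follow.
\end{proof}

\section{Construction of the scattering map}\label{sec:direct}

\begin{definition}[Jost pairs]\label{def:pair}
A Jost pair for $u\in L^2(\R)$ consists of $m:\R\times(0,\infty)\to\C$ and $\beta\in L^2(0,\infty)$ with the following properties, for all $x,y\in\R$.
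\begin{enumerate}
\item On $(0,\infty)$, $2\pi\dd\mu_{x,y}=m(x,\lambda)\overline{m(y,\lambda)}\dd\lambda$ and $2\pi\dd\tau_x=\beta(\lambda)m(x,\lambda)\dd\lambda$.
\item The function $f=m(x,\cdot)$ is locally absolutely continuous, bounded near $\infty$, and satisfies \eqref{eq:FA3} with $M=M(x,\cdot)$.
\end{enumerate}
\end{definition}

By Section~\ref{sec:Lax}, a Jost pair provides, for each $x$, a solution of \eqref{eq:FA1}--\eqref{eq:FA3} with $a=1$ and $f_j=\varphi_j(x)$. It is admissible, since \eqref{eq:kernel} gives $b=2\pi\mu_{x,x}(\{0\})$. By \eqref{eq:bound}, the quantity $K$ is bounded uniformly in $x$. We write $g(x,\lambda)=\ee^{-\ii\lambda x}m(x,\lambda)$ and $\nu(x)=g(x,\infty)$. We say that the pair is \emph{normalized} if $\nu=\ee^{\ii U}$.

Let us record what follows from property (1) alone. Let $Z$ be the set of $\lambda$ such that $m(x,\lambda)\neq0$ for some rational $x$. The vectors $\phi(L_u)e_x$, with $\phi\in C_c(0,\infty)$ and $x$ rational, span a dense subspace of the positive spectral subspace. Hence the map $\phi(L_u)e_x\mapsto\phi\,\overline{m(x,\cdot)}$ extends to a unitary operator from that subspace onto $L^2(Z,\mathrm d\lambda/2\pi)$, which turns $L_u$ into multiplication by $\lambda$. This is the distorted Fourier transform. It sends the positive spectral part of $\Pi f$ to $\int f\overline m\dd x$ when $f\in L^1\cap L^2$, and that of $\Pi u$ to $\mathbf 1_Z\beta$. Thus
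\begin{equation}\label{eq:sigma}
2\pi\dd\sigma=\mathbf 1_Z|\beta|^2\dd\lambda\qquad\text{on }(0,\infty).
\end{equation}

\begin{lemma}\label{lem:asym}
For every Jost pair and every $\lambda>0$, $g(x,\lambda)-\nu(x)\to0$ as $x\to-\infty$. If $(m,\beta)$ is normalized, then \eqref{eq:Jost} holds, $Z=(0,\infty)$, and every Jost pair for $u$ has the form $(\omega m,\overline\omega\beta)$ with a constant $\omega$ of modulus $1$.
\end{lemma}

\begin{proof}
Let $I\subset(0,\infty)$ be a compact interval, and let $\chi\in C_c^\infty(0,\infty)$ be equal to $1$ near $I$. For $\lambda\in I$,
\[
M^+(x,\lambda)=1+\ii\,\Pi\big(\ee^{\ii x\cdot}\chi\beta g(x,\cdot)\big)(\lambda)+\big((1-\chi(L_u))R(\lambda)\Pi u\big)(x).
\]
The last term describes a compact subset of $H^1$ as $\lambda$ runs over $I$, so it tends to $0$ uniformly as $x\to-\infty$. By Lemma~\ref{lem:reg}, the functions $\chi\beta g(x,\cdot)$ stay in a compact subset of $L^2$, so the middle term tends to $0$ in $L^2$. Thus $M^+(x,\cdot)\to1$ in $L^2(I)$. By \eqref{eq:FA3} and the Riemann--Lebesgue lemma, the oscillation of $g(x,\cdot)$ on $I$ tends to $0$. The first assertion now follows from \eqref{eq:equi}.

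If the pair is normalized, we obtain \eqref{eq:Jost}, and therefore $Z=(0,\infty)$. By property (1), any other Jost pair is $(\omega m,\overline\omega\beta)$ for a unimodular function $\omega(\lambda)$. Applying the first assertion to both pairs, we see that $\omega$ is constant.
\end{proof}

For a normalized pair, \eqref{eq:sigma} and Proposition~\ref{prop:kernel} give the Plancherel formula
\begin{equation}\label{eq:Planch}
\frac12\|u\|_{L^2}^2=\|\Pi u\|_{L^2}^2=2\pi\sum_j|\lambda_j|+\frac1{2\pi}\int_0^\infty|\beta|^2\dd\lambda.
\end{equation}

\begin{proposition}[Stability of Jost pairs]\label{prop:stab}
Let $u_n\rightharpoonup u$ in $L^2$, and let $(m_n,\beta^n)$ be normalized Jost pairs for $u_n$. Assume that either $(u_n)$ or $(\beta^n)$ converges strongly in $L^2$. Then $u$ has a normalized Jost pair $(m,\beta)$. Moreover, $\beta^n\to\beta$ in $L^2$, and $m_n(x,\cdot)\to m(x,\cdot)$ locally uniformly for every $x$.
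\end{proposition}

\begin{proof}
Since normalized pairs are unique, we may extract subsequences. In both cases, the measures $|\beta^n|^2\dd\lambda$ converge narrowly to a measure without atoms. If $u_n\to u$, this follows from \eqref{eq:sigma}, Lemma~\ref{lem:weak} and Proposition~\ref{prop:kernel}. Hence, given $\epsilon>0$, the same cover can be used in Lemma~\ref{lem:reg} for all large $n$. By \eqref{eq:equi}, the functions $g_n(x,\cdot)$ form a relatively compact subset of $C([\epsilon,\infty])$.

We extract a subsequence which converges for all rational $x$ and all $\epsilon$. It then converges for all real $x$, because
\[
\int_0^\infty\frac{|m_n(x,\xi)-m_n(y,\xi)|^2}{1+\xi^2}\dd\xi\leq C\|e_x-e_y\|_{H^{-1}}^2.
\]
Let $m$ be the limit of $m_n$. Since $\int_0^xu_n\to U(x)$, we have $g(x,\infty)=\ee^{\ii U(x)}$. We may also assume that $\beta^n\rightharpoonup\beta$. By Lemma~\ref{lem:weak}, $(m,\beta)$ has property (1).

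If $u_n\to u$ strongly, \eqref{eq:sigma} gives
\[
\lim_n\|\beta^n\|_{L^2}^2=2\pi\sigma((0,\infty))\leq\|\beta\|_{L^2}^2.
\]
So $\beta^n\to\beta$ strongly in both cases. Take $I$ and $\chi$ as in the previous proof. Then $\chi\beta^nm_n(x,\cdot)$ converges in $L^2$. Its contribution to $M_n^+(x,\cdot)$ therefore converges in $L^2$. The rest of $M_n(x,\cdot)$ is holomorphic and uniformly bounded near $I$, and it converges off the real axis. Thus $M_n^+(x,\cdot)\to M^+(x,\cdot)$ in $L^2(I)$, and \eqref{eq:FA3} passes to the limit.
\end{proof}

\begin{proposition}[The direct problem]\label{prop:direct}
Every $u\in L^2(\R)$ has a unique normalized Jost pair $(m,\beta)$, and $\mathcal S:L^2(\R,\R)\to\mathscr S$ is continuous. If $u\in L^\infty$ and $xu\in L^2$, then
\begin{equation}\label{eq:minus}
(m_-,\beta_-)=(\omega m,\overline\omega\beta),\qquad\omega=\exp\Big(\ii\int_{-\infty}^0u\Big).
\end{equation}
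\end{proposition}

\begin{proof}
First let $u\in C_c^\infty(\R)$. The pair $(m_-,\beta_-)$ has property (1) by Proposition~\ref{prop:known}. The integral equation for $m_-$ can be solved on the support of $u$, where it depends smoothly on $\lambda$. By \eqref{eq:commG}, $h=(x+\ii\partial_\lambda)m_-$ solves
\[
h=-\frac{\ii\overline{\beta_-}}{2\pi\lambda}+G_{\lambda+\ii0}*(uh).
\]
Hence $h=-\ii\overline{\beta_-}M^+/(2\pi\lambda)$, which is \eqref{eq:FA3}. Next, $G_{\lambda+\ii0}-\ii\ee^{\ii\lambda x}\mathbf 1_{x>0}$ has $L^2$ norm $O(\lambda^{-1/2})$. So $g=\ee^{-\ii\lambda x}m_-$ satisfies
\[
g(x)=1+\ii\int_{-\infty}^xug+O\big(\lambda^{-1/2}\|g\|_{L^\infty}\big).
\]
By Gronwall's lemma, $g(x)\to\exp(\ii\int_{-\infty}^xu)$ as $\lambda\to\infty$. This gives a normalized Jost pair satisfying \eqref{eq:minus}.

The general case follows by density, from Proposition~\ref{prop:stab}. If $u\in L^\infty$ and $xu\in L^2$, we approximate $u$ by test functions in $L^1\cap L^2$. The functions $m_n(\cdot,\lambda)$ are uniformly bounded by Lemma~\ref{lem:reg}, so the integral equation passes to the limit, and \eqref{eq:minus} follows.

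Finally, let $u_n\to u$ in $L^2$. Then $\beta^n\to\beta$ by Proposition~\ref{prop:stab}. Each $\lambda_j^n$ converges to $\lambda_j$ by norm resolvent convergence, and the convergence holds in $\ell^1$ by \eqref{eq:Planch}. The parameters $\gamma_j^n$ converge by Lemma~\ref{lem:eig}.
\end{proof}

\section{Uniqueness of the potential}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Let $u_1,u_2\in L^2(\R)$ have the same parameters $(\lambda_j,\gamma_j)$, and Jost pairs $(m_1,\beta)$, $(m_2,\beta)$ with the same $\beta$. If $\nu_1(x_0)=\nu_2(x_0)$ for some $x_0\in\R$, then $u_1=u_2$ and $m_1=m_2$. In particular, $\mathcal S$ is injective.
\end{proposition}

\begin{proof}
Set $\omega=\nu_1\overline{\nu_2}$. By Lemma~\ref{lem:asym} and Proposition~\ref{prop:direct}, $|\omega|=1$ and $\omega'=\ii(u_1-u_2)\omega$. For each $x$, subtract $\omega(x)$ times the solution given by $u_2$ from the solution given by $u_1$. By Corollary~\ref{cor:coer}, the result is an admissible solution, with $a=1-\omega(x)$ and $\nu=0$.

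As $\lambda\to\ii\infty$, the function $-\lambda(M_k(\cdot,\lambda)-1)=-\lambda(L_{u_k}-\lambda)^{-1}\Pi u_k$ tends to $\Pi u_k$ in $L^2$. Hence \eqref{eq:A} reads
\[
|\Pi u_1(x)-\omega(x)\Pi u_2(x)|\leq\frac{E(s)}\pi|1-\omega(x)|\qquad\text{for a.e. }x,
\]
where $s$ denotes the common data. Since $u_k=2\Re\Pi u_k$, we deduce that
\[
|\omega'|=|u_1-u_2|\leq2\Big(|\Pi u_2|+\frac{E(s)}\pi\Big)|1-\omega|.
\]
The coefficient on the right is locally integrable, and $\omega(x_0)=1$. Gronwall's lemma gives $\omega\equiv1$. Thus $u_1=u_2$, and $m_1=m_2$ by Lemma~\ref{lem:asym}.
\end{proof}

\section{Construction of a potential from regular data}\label{sec:model}

Throughout this section, $s\in\mathscr S$ satisfies $N<\infty$ and $\beta\in C_c^\infty(0,\infty)$. Such data are dense in $\mathscr S$. We shall build a model for the pair $(L_u,X^*)$.

Let $\mathcal H=\C^N\oplus L^2((0,\infty),\mathrm d\lambda/2\pi)$, and let $\Lambda$ be the operator of multiplication by $\lambda_j$ and by $\lambda$. Set $\bb=((\beta_j),\beta)\in\mathcal H$ and $\mathcal D=\C^N\oplus H^1(0,\infty)$. Fix $\alpha\in\R$. For $f\in\mathcal D$, define
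\[
\Gamma_f(\zeta)=I(f)+\langle(\Lambda-\zeta)^{-1}f,\bb\rangle.
\]
This function is holomorphic near $0$, and we choose the constant $I(f)$ so that
\begin{equation}\label{eq:bc}
\Gamma_f(0)=\ee^{\ii\alpha}f(0).
\end{equation}
Let $\Gamma_{f,j}$ be the constant term of its Laurent expansion at $\lambda_j$, and let $\Gamma_f^\pm(\lambda)=\Gamma_f(\lambda\pm\ii0)$. We define an operator $Y$ with domain $\mathcal D$ by
\[
(Yf)_j=-\overline{p_j}f_j+\frac{\ii\beta_j}{2\pi\lambda_j}\Gamma_{f,j},\qquad(Yf)(\lambda)=\ii f'(\lambda)+\frac{\ii\beta(\lambda)}{2\pi\lambda}\Gamma_f^-(\lambda).
\]

\begin{lemma}\label{lem:model}
For $f,g\in\mathcal D$,
\begin{equation}\label{eq:Green}
\langle Yf,g\rangle-\langle f,Yg\rangle=-\frac{\ii}{2\pi}I(f)\overline{I(g)}.
\end{equation}
If moreover $\Lambda f\in\mathcal D$, then
\begin{equation}\label{eq:comm}
I(\Lambda f)=-\langle f,\bb\rangle,\qquad Y\Lambda f-\Lambda Yf=\ii f-\frac{\ii}{2\pi}I(f)\bb.
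\end{equation}
\end{lemma}

\begin{proof}
We integrate $\zeta^{-1}\Gamma_f(\zeta)\overline{\Gamma_g(\overline\zeta)}$ over a large circle, and we shrink the contour onto $0$, the points $\lambda_j$ and the support of $\beta$. We have $\Gamma_f^+-\Gamma_f^-=\ii\overline\beta f$ and $\beta_j^2/\lambda_j^2=4\pi\Im p_j$. Using \eqref{eq:bc}, we find
\begin{multline*}
I(f)\overline{I(g)}=f(0)\overline{g(0)}-\frac1{2\pi}\int_0^\infty\big(\beta\,\Gamma_f^-\,\overline g+\overline\beta f\,\overline{\Gamma_g^-}\big)\frac{\dd\lambda}\lambda\\
-\sum_j\Big(4\pi(\Im p_j)f_j\overline{g_j}+\frac{\beta_j}{\lambda_j}\big(\Gamma_{f,j}\overline{g_j}+f_j\overline{\Gamma_{g,j}}\big)\Big).
\end{multline*}
Multiplying by $-\ii/2\pi$ gives \eqref{eq:Green}. Next, \eqref{eq:bc} applied to $\Lambda f$ gives $I(\Lambda f)=-\langle f,\bb\rangle$. Therefore $\Gamma_{\Lambda f}(\zeta)=\zeta(\Gamma_f(\zeta)-I(f))$, and $\Gamma_{\Lambda f,j}=\lambda_j(\Gamma_{f,j}-I(f))-\beta_jf_j$. Inserting these formulas in the definition of $Y$, we get \eqref{eq:comm}.
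\end{proof}

\begin{lemma}\label{lem:unitary}
There exists a unitary operator $\mathcal F:L^2_+\to\mathcal H$ such that $Y=\mathcal FX^*\mathcal F^{-1}$ and $I\circ\mathcal F=I_+$.
\end{lemma}

\begin{proof}
The operator $Y$ differs from $0\oplus\ii\partial_\lambda$ by an operator which is compact from $\mathcal D$ to $\mathcal H$. Hence $Y-z$ is Fredholm, with index $0$ if $\Im z>0$ and index $1$ if $\Im z<0$. Let $Y_0$ be the restriction of $Y$ to the hyperplane $\ker I$ of $\mathcal D$. It is densely defined, and symmetric by \eqref{eq:Green}. So $Y_0-z$ is injective for $z\notin\R$. Counting indices, it is onto if $\Im z<0$, and its range has codimension $1$ if $\Im z>0$. Thus $Y_0$ is maximal symmetric, with the same deficiency indices as $X$. Both $Y$ and $Y_0^*$ extend $Y_0$ by one dimension, and $Y\subset Y_0^*$ by \eqref{eq:Green}, so $Y=Y_0^*$. By von Neumann's structure theorem for maximal symmetric operators \cite{AG93}, $Y_0$ is the orthogonal sum of a copy of $X$ and of a self-adjoint operator $H$.

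We show that the second summand is trivial. Otherwise, take a unit vector $g_0$ in the domain of $H$, and set $g(\eta)=\ee^{-\ii\eta H}g_0$, so that $I(g(\eta))=0$. Choose $\kappa\geq E(s)/\pi$ with $\Lambda+\kappa\geq1$, and set $Q=(\Lambda+\kappa)^{-1}$. Applying \eqref{eq:comm} to $f=Qg$, we obtain
\[
\kappa I(Qg)=\langle Qg,\bb\rangle,\qquad YQg-QYg=-\ii Q^2g+\frac{\ii}{2\pi}I(Qg)\,Q\bb.
\]
Together with \eqref{eq:Green}, this gives
\[
\frac{\mathrm d}{\mathrm d\eta}\langle Qg,g\rangle=\|Qg\|^2-\frac{|\langle Qg,\bb\rangle|^2}{2\pi\kappa}\geq\frac12\|Qg\|^2\geq\frac12\langle Qg,g\rangle^2.
\]
Since $0<\langle Qg,g\rangle\leq1$ for all $\eta$, this is absurd. We have thus found $\mathcal F$ with $Y=\mathcal FX^*\mathcal F^{-1}$. Comparing \eqref{eq:Green} with \eqref{eq:Xstar}, we get $I\circ\mathcal F=I_+$ after multiplying $\mathcal F$ by a unimodular constant.
\end{proof}

\begin{lemma}\label{lem:potential}
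The potential $u^\alpha:=2\Re(\mathcal F^{-1}\bb)\in L^2(\R)$ has the parameters $(\lambda_j,\gamma_j)$, and it admits a Jost pair $(m^\alpha,\beta)$ such that
\begin{equation}\label{eq:bcx}
M(x,0)=\ee^{-\ii\alpha}m^\alpha(x,0),\qquad x\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u^\alpha$, $q=\mathcal F^{-1}\bb=\Pi u$ and $k_z=\mathcal Fe_z$. Then $Yk_z=\overline zk_z$ and $I(k_z)=1$. Beyond the support of $\beta$, $k_z$ is a multiple of $\ee^{-\ii\overline z\lambda}$, so $\Lambda k_z\in\mathcal D$. We apply \eqref{eq:Green} to $\Lambda k_w$ and $k_z$, and use \eqref{eq:comm}. This gives
\[
(\overline w-z)\langle\Lambda k_w,k_z\rangle+\ii e_w(z)=\frac{\ii}{2\pi}\big(q(z)+\overline{q(w)}\big).
\]
Since $T_ue_w=(q+\overline{q(w)})e_w$, this means that $\langle\Lambda k_w,k_z\rangle=(L_ue_w)(z)$. The functions $e_w$ span a dense subspace of $H^1_+$, and $L_u$, $\Lambda$ are self-adjoint. Hence $\Lambda=\mathcal FL_u\mathcal F^{-1}$.

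The eigenvalues of $L_u$ are therefore the $\lambda_j$, and $\mathcal F\varphi_j$ is the $j$-th basis vector $\mathbf e_j$ of $\C^N$. We have $\Gamma_{\mathbf e_j,j}=I(\mathbf e_j)=-\beta_j/\lambda_j$, so
\[
-\langle X^*\varphi_j,\varphi_j\rangle=\overline{p_j}+\frac{\ii\beta_j^2}{2\pi\lambda_j^2}=p_j.
\]

Let $m^\alpha(z,\cdot)$ be the complex conjugate of the second component of $k_z$. We have $\overline{\Gamma_{k_z}(\overline\zeta)}=1+(R(\zeta)q)(z)$. So the equation $Yk_z=\overline zk_z$ and the condition \eqref{eq:bc} give \eqref{eq:FA3} and \eqref{eq:bcx}, with $z$ in place of $x$. Now let $z\to x\in\R$. Since $e_z\to e_x$ in $H^{-1}$, the vectors $(\Lambda+\ii)^{-1}k_z$ converge in $\mathcal H$. As $\beta\in C_c^\infty(0,\infty)$, the right-hand side of \eqref{eq:FA3} converges in $L^2$. Hence $m^\alpha(z,\cdot)$ converges in $H^1(0,\ell)$ for every $\ell$. The limit satisfies \eqref{eq:FA3} and \eqref{eq:bcx}, and it is a multiple of $\ee^{\ii\lambda x}$ for large $\lambda$. Property (1) of Definition~\ref{def:pair} holds because $\mathcal F$ is unitary and $\mathcal Fq=\bb$.
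\end{proof}

It remains to choose $\alpha$ so that this Jost pair is normalized.

\begin{proposition}\label{prop:dense}
There exists $\alpha\in\R$ such that $\mathcal S(u^\alpha)=s$.
\end{proposition}

\begin{proof}
Let $\nu_\alpha$ be the value $\nu(0)$ for the pair $(m^\alpha,\beta)$. By Lemma~\ref{lem:asym}, we need to find $\alpha$ with $\nu_\alpha=1$. First we note that $\nu_0\neq\nu_\pi$. Otherwise Proposition~\ref{prop:unique} shows that the two potentials and the two pairs coincide, and \eqref{eq:bcx} forces $m^0(x,0)=0$ for all $x$. Since $\beta$ vanishes near $0$, \eqref{eq:FA3} gives $m^0(\cdot,\lambda)=0$ for small $\lambda$, which contradicts Lemma~\ref{lem:asym}.

Let $\mathcal E$ be the space of all solutions of \eqref{eq:FA1}--\eqref{eq:FA3} at $x=0$. For such a solution, $M$ is holomorphic near $0$ and $f$ is constant near $0$. Letting $\lambda\to0$ in \eqref{eq:bil}, we find $b_{12}=0$ and
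\[
M_1(0)\overline{M_2(0)}-f^1(0)\overline{f^2(0)}=a_1\overline{a_2}-\nu_1\overline{\nu_2}.
\]
By Corollary~\ref{cor:coer}, the map $(a,\nu):\mathcal E\to\C^2$ is injective. It is onto because $\nu_0\neq\nu_\pi$. So we can define a linear map $\mathcal T:(a,\nu)\mapsto(M(0),f(0))$ on $\C^2$. It preserves the form $|z_1|^2-|z_2|^2$, hence it is invertible. The vector $\mathcal T(1,1)$ is isotropic, so it is a multiple of $(\ee^{-\ii\alpha},1)$ for some $\alpha$. By \eqref{eq:bcx}, so is $\mathcal T(1,\nu_\alpha)$. Therefore $\nu_\alpha=1$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We already know that $\mathcal S$ is continuous and injective, and the norm identity is \eqref{eq:Planch}. Let $(u_n)$ be a sequence such that $\mathcal S(u_n)\to s\in\mathscr S$. By \eqref{eq:Planch}, it is bounded in $L^2$. Let $u$ be the weak limit of a subsequence.

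By Proposition~\ref{prop:stab}, the last component of $\mathcal S(u)$ is that of $s$. By strong resolvent convergence, every negative eigenvalue of $L_u$ is a limit of eigenvalues of $L_{u_n}$, hence it is one of the $\lambda_j$. By Lemma~\ref{lem:eig}, every $\lambda_j<0$ is an eigenvalue of $L_u$, with parameter $p_j$. Thus $\mathcal S(u)=s$. Now \eqref{eq:Planch} gives
\[
\|u_n\|_{L^2}^2=2E(\mathcal S(u_n))\longrightarrow2E(s)=\|u\|_{L^2}^2,
\]
so the convergence is strong. By injectivity, the whole sequence converges to $u$. This shows that $\mathcal S$ has closed range and continuous inverse. The range is dense by Proposition~\ref{prop:dense}, so it is equal to $\mathscr S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
Uniqueness follows from Corollary~\ref{cor:coer}. Let $u_1=\mathcal S^{-1}(s)$, and let $u_2$ be the potential obtained by changing $\beta$ into $-\beta$. The normalized Jost pair of $u_1$, and the opposite of that of $u_2$, have the same coefficient $\beta$. They satisfy $\nu_1(0)=1$ and $\nu_2(0)=-1$. By Proposition~\ref{prop:unique}, $\nu_1(x)\neq\nu_2(x)$ for every $x$. Linear combinations of the two corresponding admissible solutions thus achieve every value of $(a,\nu)$. In particular,
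\[
M^{0,1}=\frac{M_1-M_2}{\nu_1-\nu_2},\qquad M_1=M^{1,0}+\nu_1M^{0,1}.
\]
Since $-\lambda(M_k-1)\to\Pi u_k$ in $L^2$, the limits $A$ and $B$ exist in $L^2_{\mathrm{loc}}$, and $\Pi u_1=A+B\ee^{\ii U}$ with $U(x)=\int_0^xu_1$. So $U$ solves \eqref{eq:ODE}. This equation has only one solution, because $B$ is locally integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FA}]
By \eqref{eq:minus}, $(m_-,\beta_-)$ is a Jost pair. It provides a solution, which has the required behavior at $0$ by Proposition~\ref{prop:known}, and for which $-\lambda(M-1)\to\Pi u$. Consider two solutions with this behavior and with $a=1$, possibly equal. Since $N<\infty$, the left-hand side of \eqref{eq:bil} tends to
\[
M_1(0)\overline{M_2(0)}-f^1(0)\overline{f^2(0)}=0
\]
as $\lambda\to0$ along the imaginary axis. Hence $b_{12}=0$ and $\nu_1\overline{\nu_2}=1$. It follows that both solutions are admissible and that $\nu_1=\nu_2$. They coincide by Corollary~\ref{cor:coer}.
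\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
The conditions $u\in H^2$, $x^2u\in L^2$ are preserved by the flow \cite{Ior86}. Under these conditions, it is proved in \cite{GGM26a} that, as $t\to+\infty$,
\[
u(t,x)-\sum_{j=1}^N\frac{2\Im p_j}{|x+2\lambda_jt+p_j|^2}-\ee^{t\partial_x|D|}u_\infty(x)\longrightarrow0\qquad\text{in }H^1,
\]
where $u_\infty$ is real valued and $\widehat{u_\infty}=\beta_-$ on $(0,\infty)$. Such an expansion is unique. Comparing those obtained from two different initial times, we get the evolution of $\lambda_j$, $\gamma_j$ and $\beta_-$. By \eqref{eq:minus}, this proves the corollary for Schwartz data. The general case follows from the continuity of the flow and of $\mathcal S$ on $L^2$, after extracting a convergent subsequence of the phases.
\end{proof}

\begin{remark}
The special case $\beta=0$ also answers two questions raised in \cite{GG26}. By \cite{Sun21}, all data with $\beta=0$ and $1\leq N<\infty$ come from finite multisolitons. By Theorem~\ref{thm:main} and \cite[Appendix A]{GG26}, the potentials with $\beta=0$ and $N=\infty$ are therefore exactly the infinite-order multisolitons. Their asymptotic soliton parameters $(p_j)$ range over all sequences in the upper half-plane with strictly increasing imaginary parts and $\sum_j1/\Im p_j<\infty$, and each such sequence occurs once.
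\end{remark}

\end{document}
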